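\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perv}{Perv}
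\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[A $p$-adic decomposition theorem and local cohomology]{A decomposition theorem for $p$-adic \'etale sheaves and the length of local cohomology modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the decomposition theorem for \'etale $\Q_p$-sheaves in characteristic $p$: the direct image of the constant sheaf under a proper map from a smooth variety is a direct sum of shifted simple perverse sheaves, each supported on the whole image. There is no restriction on $p$ or on the dimension. We deduce Koll\'ar's torsion-freeness theorem for Witt canonical sheaves, whose birational case is Baudin's Grauert--Riemenschneider vanishing theorem. For an arbitrary ideal $I$ of a polynomial ring $R$, we determine all composition factors of the $p$-adic counterpart of $H^j_I(R)$, and we obtain from them a lower bound on the $F$-module and $D$-module length of $H^j_I(R)$.
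\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and let $I$ be an ideal of $R=k[x_1,\dots,x_n]$. Lyubeznik \cite{Lyu} proved that $H^j_I(R)$ has finite length both as an $F$-module and as a $D$-module. Katzman, Ma, Smirnov and Zhang \cite{KMSZ} took up the problem of finding this length. For $j$ equal to the height of $I$, they computed it when $R/I$ has an isolated non-$F$-rational point, and bounded it from above when $R/I$ is graded with a one-dimensional non-$F$-rational locus. They also gave a lower bound when $R/I$ is $F$-pure. For related work see \cite{Bli,Bit,HW}.

In characteristic $0$, the composition factors of $H^j_I(R)$ can be read off from resolutions of singularities, thanks to the decomposition theorem \cite{BBD}. In characteristic $p$, the Riemann--Hilbert correspondence \cite{EK} turns $H^j_I(R)$ into a perverse $\F_p$-sheaf, and for such sheaves the decomposition theorem is false. So is its coherent counterpart, Koll\'ar's theorem \cite{Kol} that the sheaves $R^if_*\omega_X$ are torsion-free. Even the birational case of the latter, Grauert--Riemenschneider vanishing, fails up to nilpotence of the Cartier operator \cite{BBK}.

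Baudin \cite{Ba1} recently showed that Grauert--Riemenschneider vanishing is restored if one passes to Witt vectors and inverts $p$. For fibrations, Baudin, Bernasconi and Posva \cite[Theorem B]{BBP} proved that the sheaves $R^1f_*W_m\cO_X$ are torsion-free, up to a uniform power of $p$, when the base is a curve. We show that passing to $p$-adic coefficients restores the entire decomposition theorem.

\begin{theorem}[Theorem \ref{thm:decomposition}]\label{thm:A}
Let $f\colon X\to Y$ be a proper surjective morphism of $k$-varieties with $X$ smooth. Set $d=\dim Y$ and $r=\dim X-d$, and let $X_{\bar\eta}$ be the geometric generic fiber. Then the Galois representations $H^b(X_{\bar\eta},\Q_p)$ are semisimple, and
\[
Rf_*\Q_p\cong\bigoplus_{b=0}^{r}\IC_Y\bigl(H^b(X_{\bar\eta},\Q_p)\bigr)[-d-b].
\]
\end{theorem}

In contrast with the $\ell$-adic theorem, no summand has support smaller than $Y$. For instance, if $f$ is a resolution of singularities, then $Rf_*\Q_p[d]$ is a simple perverse sheaf. On the coherent side we obtain the following version of Koll\'ar's theorems.

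\begin{theorem}[Theorem \ref{thm:witt}]\label{thm:B}
For $f$ as above, there is an integer $e$ such that $p^e$ kills the torsion subsheaf of $R^if_*W\omega_X$ for every $i$, and kills $R^if_*W\omega_X$ for $i>r$. Moreover, as a complex of Cartier crystals, $Rf_*W_m\omega_X$ splits as $\bigoplus_iR^if_*W_m\omega_X[-i]$ up to multiplication by $p^e$, for every $m$.
\end{theorem}

Here a torsion section is one that vanishes on a dense open set. For birational $f$ this gives the vanishing $R^if_*W\omega_{X,\Q}=0$, $i>0$, of \cite[Theorem A]{Ba1}, by a different proof.

We return to local cohomology. Let $X=V(I)$. The module $H^j_I(R)$ corresponds to the perverse cohomology sheaf $\cP^{n-j}(\F_{p,X})$, whose $p$-adic counterpart is $\cP^{n-j}(\Q_{p,X})$. Choose a proper hypercovering $X_\bullet\to X$ by smooth $k$-schemes. For a closed subvariety $Z\subseteq X$, keep only the components of $X_a$ whose image is exactly $Z$, and let $C^{a,b}_Z$ be the $b$-th $\Q_p$-cohomology of their geometric generic fiber over $Z$. For fixed $b$ these spaces form a complex $C^{\bullet,b}_Z$ of Galois representations.

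\begin{theorem}[Theorem \ref{thm:factors} and Corollary \ref{cor:length}]\label{thm:C}
The semisimplification of $\cP^{n-j}(\Q_{p,X})$ is
\[
\bigoplus_Z\ \bigoplus_{a+b=n-j-\dim Z}\IC_Z\bigl(H^a(C^{\bullet,b}_Z)\bigr).
\]
Consequently, if $\bar l(V)$ denotes the length of the reduction modulo $p$ of a representation $V$, then
\[
l_{D(R,k)}(H^j_I(R))\ \geq\ l_{F_R}(H^j_I(R))\ \geq\ \sum_Z\ \sum_{a+b=n-j-\dim Z}\bar l\bigl(H^a(C^{\bullet,b}_Z)\bigr).
\]
\end{theorem}

Nothing is assumed here about $I$, $j$ or $p$. The bound is attained in many cases, but it cannot detect $p$-torsion in cohomology (Example \ref{ex:cone}).

The usual proofs of the decomposition theorem do not carry over to $\Q_p$-sheaves, which have no Verdier duality and no hard Lefschetz theorem. Abe and Caro \cite{AC} developed a theory of weights for arithmetic $\mathcal D$-modules, but $p$-adic \'etale cohomology sees only the unit-root part of an $F$-isocrystal, and this part is usually not overconvergent. Our proof has three steps. Semisimplicity at the generic point comes from the minimal slope theorem of Tsuzuki \cite{Tsu} and D'Addezio \cite{DA}; for abelian schemes this consequence is \cite[Theorem 1.1.2]{DA}. In codimension one we prove a local invariant cycle theorem, using the full faithfulness theorem of de Jong and Kedlaya \cite{dJ2,Ked}. Results of this kind for semistable families appear in \cite{CT,Wu}. The third step excludes supports of every codimension at once. We use a version of Brylinski's Radon transform \cite{Bry}, which is exact by the Artin vanishing theorem of \cite{BBLSZ}, to turn any composition factor with small support into one supported on a divisor. A Radon transform is used in a similar spirit in \cite{Bei}.

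Section \ref{sec:prelim} sets up perverse $\Q_p$-sheaves. Sections \ref{sec:generic} and \ref{sec:codim1} treat the generic point and the points of codimension one, and Section \ref{sec:decomposition} completes the proof of Theorem \ref{thm:A}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:witt} and \ref{sec:length}, which are independent of each other.

\section{Preliminaries}\label{sec:prelim}

The field $k$ is algebraically closed of characteristic $p$. All $k$-schemes are separated and of finite type, and a variety is an integral $k$-scheme. We write $\bar\eta_Z$ for a geometric generic point of a variety $Z$, and $G_E=\Aut(\bar E/E)$ for a field $E$. Representations are continuous and finite dimensional. We set $\Lambda=\Q_p/\Z_p$.

\subsection*{Perverse $\F_p$-sheaves}
Let $Y$ be a $k$-scheme. Following Gabber \cite{Gab}, a bounded complex $K$ of \'etale sheaves on $Y$ lies in perverse degrees $\leq0$, respectively $\geq0$, if for all $y\in Y$
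\[
H^i(K_{\bar y})=0\ \text{ for } i>-\dim\overline{\{y\}},\qquad\text{respectively}\qquad H^i_{\bar y}(K)=0\ \text{ for } i<-\dim\overline{\{y\}}.
\]
Here $H^i_{\bar y}$ is local cohomology at the closed point of the strict henselization. We denote perverse cohomology by $\cP^c$. We use the following facts, for which \cite[\S2]{Cass} and \cite[\S4]{BBLSZ} are general references.
\begin{enumerate}
\item[(P1)] These conditions define a bounded $t$-structure on $D^b_c(Y,\F_p)$. Objects of its heart have finite length and lie in ordinary degrees $[-\dim Y,0]$. The simple objects correspond, by taking the support and the generic stalk, to pairs consisting of a closed subvariety $Z$ and an irreducible $\F_p$-representation of $G_{k(Z)}$ \cite[\S\S10--12]{Gab}.
\item[(P2)] If $f$ is affine, then $Rf_!$ is $t$-exact \cite[Theorem 1.1]{BBLSZ}.
\item[(P3)] If $f$ is smooth of relative dimension $N$, then $f^*[N]$ is $t$-exact. If $L$ is locally constant on a smooth variety $Y$, then $L[\dim Y]$ is perverse.
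\item[(P4)] The category of $F$-finite $F_R$-modules is anti-equivalent to the category of constructible perverse $\F_p$-sheaves on $\A^n$. This preserves supports and sends $H^j_I(R)$ to $\cP^{n-j}(\F_{p,V(I)})$ \cite[\S\S5 and 11]{EK}.
\end{enumerate}
By definition, extension by zero from an open set and restriction to a closed set are right $t$-exact.

\subsection*{Perverse $\Q_p$-sheaves}
It is convenient to model $p$-adic sheaves on $\Lambda$ rather than on $\Z_p$, so that no inverse systems are needed. Let $D_{\rm tor}(Y)$ be the derived $\infty$-category of complexes of abelian \'etale sheaves with $p$-power torsion cohomology, and let $D_0(Y)$ be the subcategory of bounded constructible complexes. The simple perverse $\F_p$-sheaves generate $D_0(Y)$, and their $\Hom$ groups in degrees $\leq0$ are the same over $\Z$ as over $\F_p$. Hence their iterated extensions form the heart $\mathcal A(Y)$ of a bounded $t$-structure on $D_0(Y)$. It is a finite length category with the same simple objects.

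Since $Y$ has finite $p$-cohomological dimension, the objects of $D_0(Y)$ are compact generators of $D_{\rm tor}(Y)$ (cf.\ \cite[\S6.4]{BS}). So the $t$-structure extends to $D_{\rm tor}(Y)$, compatibly with filtered colimits and with heart $\Ind\mathcal A(Y)$ \cite[Proposition 2.13]{AGH}. The finite length objects of this heart are those of $\mathcal A(Y)$. The vanishing conditions on stalks and local cohomology, and the exactness statements above, persist by d\'evissage and passage to the limit.

For $K\in D_{\rm tor}(Y)$ put $K_m=R\mathcal{H}om(\Z/p^m,K)$, so that $K=\varinjlim K_m$. We call $K$ \emph{cofinite} if $K_1\in D_0(Y)$, and \emph{lisse} if in addition $K_1$ has locally constant cohomology. The functors $f^*$ and $Rf_!$ preserve cofiniteness. For $M$ in the heart, ${}_{p^m}M$ denotes the kernel of $p^m$.

\begin{lemma}\label{lem:cofinite}
Let $M\in\Ind\mathcal A(Y)$ and suppose that ${}_pM$ has finite length. Then for some $e$ the object $M^\circ=p^eM$ is $p$-divisible and $M/M^\circ$ has finite length. In particular $p^e$ kills $M/p^mM$ for all $m$, and all subquotients of $M$ are cofinite.
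\end{lemma}
\begin{proof}
Choose $e$ such that ${}_pM\cap p^mM$ is constant for $m\geq e$. Then $p^m\colon{}_{p^{m+1}}M^\circ\to{}_pM^\circ$ is onto for all $m$, so the length of ${}_{p^m}M^\circ$ is $m$ times that of ${}_pM^\circ$. By counting lengths, $p\colon{}_{p^{m+1}}M^\circ\to{}_{p^m}M^\circ$ is onto. Thus $M^\circ$ is divisible, and it follows that ${}_{p^e}M\to M/M^\circ$ is onto. Now ${}_pM$ and $M/pM$ have finite length, which means that $M$ is cofinite. The same applies to any subobject of $M$, and a cone of a map of cofinite complexes is cofinite.
\end{proof}

By the lemma and the triangle $K_1\to K\xrightarrow{p}K$, a cofinite complex is bounded for the perverse $t$-structure and has cofinite perverse cohomology. Let $D(Y,\Q_p)$ be the triangulated category of cofinite complexes with all $\Hom$ groups tensored with $\Q$. We write $\Q_p$ for the object $\Lambda$. This category inherits a $t$-structure, whose heart $\Perv(Y,\Q_p)$ is the quotient of the category of cofinite perverse sheaves by $\mathcal A(Y)$. The class
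\[
\rho(M)=[{}_pM]-[M/pM]=[{}_pM^\circ]\in K_0(\mathcal A(Y))
\]
is additive on $\Perv(Y,\Q_p)$ by the snake lemma. It is effective, and nonzero on nonzero objects. Therefore every object of $\Perv(Y,\Q_p)$ has finite length.

The stalks of $K\in D(Y,\Q_p)$ are the finite dimensional vector spaces
\[
H^i(K)_{\bar y}=\Hom(\Lambda,H^i(K_{\bar y}))\otimes\Q .
\]
For proper $f\colon X\to Y$, the stalks of $Rf_*\Q_p$ are the usual groups $H^i(X_{\bar y},\Q_p)$. Every $K$ is lisse on the strata of a finite stratification, so $K\cong0$ if all its stalks vanish. The \emph{support} of $K$ is the closure of the set where some stalk is nonzero. We say that $P\in\Perv(Y,\Q_p)$ has \emph{pure support} $Z$ if all its composition factors have support $Z$.

\begin{lemma}\label{lem:simple}
\begin{enumerate}
\item A simple object of $\Perv(Y,\Q_p)$ has irreducible support, and remains simple on every open set meeting its support.
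\item On objects with pure support $Z$, the exact functor $P\mapsto V(P)=H^{-\dim Z}(P)_{\bar\eta_Z}$ to representations of $G_{k(Z)}$ is fully faithful. If $V(P)$ is semisimple, then so is $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
For an open immersion $j\colon U\to Y$, the functor $\cP^0j_!$ is left adjoint to the exact functor $j^*$. Let $Q$ be simple and let $0\neq Q'\subseteq j^*Q$. The map $\cP^0j_!Q'\to Q$ is nonzero, hence onto. Therefore $Q'=j^*Q$, and $U$ meets the support of $Q$ in a dense subset. This proves (1).

Let $P$ and $P'$ have pure support $Z$. Choose $U$ such that $U\cap Z$ is smooth and nonempty, and both objects are shifts of lisse sheaves on it. Then
\[
\Hom(V(P),V(P'))=\Hom(j^*P,j^*P')=\Hom(\cP^0j_!j^*P,P').
\]
The kernel and cokernel of $\cP^0j_!j^*P\to P$ vanish on $U$. So the cokernel is zero and the kernel has no nonzero map to $P'$, and the last group equals $\Hom(P,P')$. If $V(P)$ is semisimple, lifting idempotents writes $P$ as a direct sum of objects with irreducible generic stalk. Each of them has exactly one composition factor.
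\end{proof}

When $P$ has pure support $Z$ and $V=V(P)$ is semisimple, we write $P=\IC_Z(V)$.

\subsection*{Alterations}
The next lemma lets us use alterations in place of resolutions. Trace maps play the same role for Witt vector cohomology in \cite{BER,CR,BBP}. Recall that if $T$ is proper over a separably closed field of characteristic $p$, then $H^i(T,\Lambda)=0$ for $i>\dim T$ \cite[X, 5.2]{SGA4}.

\begin{lemma}\label{lem:trace}
Let $T$ be a regular integral Noetherian $\F_p$-scheme of finite dimension, and let $\pi\colon T'\to T$ be an alteration of degree $\delta$. Then there is a map $R\pi_*\Lambda\to\Lambda$ whose composite with $\Lambda\to R\pi_*\Lambda$ is multiplication by $\delta$.
\end{lemma}
\begin{proof}
We first show that $i^!\Lambda$ lies in degrees $\geq c+1$ if $i\colon Z\to T$ is a closed immersion of codimension $\geq c\geq1$. Let $A$ be a strict henselization of $T$. For $u\in H^a_Z(A)$, flatness of Frobenius gives $\Ann(Fu)=\Ann(u)^{[p]}$. As $\Ann(u)\neq0$, Nakayama's lemma shows that $Fu=u$ forces $u=0$. Also $H^a_Z(A)=0$ for $a<c$. By the Artin--Schreier sequence, $H^a_Z(\Spec A,\F_p)=0$ for $a\leq c$, and the same follows for $\Lambda$.

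Now let $Z$ be the complement of a dense open set $U$ over which $\pi$ is finite and flat. The sheaf $i^*R^a\pi_*\Lambda$ is supported on the closed set of points of $Z$ with fiber dimension $\geq a$. By the dimension inequality this set has codimension $\geq a+1$ in $T$. The first paragraph then gives $\Hom(i^*R\pi_*\Lambda,i^!\Lambda[s])=0$ for $s\leq1$. Hence every map $R\pi_*\Lambda\to\Lambda$ defined over $U$ extends uniquely to $T$. Extend the trace map of \cite[XVII, 6.2.3]{SGA4}. The composite $\Lambda\to\Lambda$ equals $\delta$ on $U$, and so on $T$.
\end{proof}

\section{Semisimplicity at the generic point}\label{sec:generic}

In this section we prove the first assertion of Theorem \ref{thm:A}. The essential input is the following theorem of D'Addezio. We write $S_1$ for the first step of the slope filtration, that is, the part of minimal slope.

\begin{theorem}[Theorem 1.2.2 in \cite{DA}]\label{thm:DA}
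Let $U$ be a smooth variety over a perfect field. Let $\cM$ be a convergent $F$-isocrystal on $U$ with constant slopes which comes from an overconvergent $F$-isocrystal. For a subobject $\cN\subseteq\cM$, let $\overline\cN$ be the smallest subobject of $\cM$ that contains $\cN$ and comes from an overconvergent $F$-isocrystal. Then $S_1(\overline\cN)=S_1(\cN)$.
\end{theorem}

Let $E_0$ be a finitely generated extension of $\F_p$. We say that a $\Q_p$-representation of $G_{E_0}$ has \emph{weight} $b$ if, after a finite extension of $E_0$, it is unramified on a smooth model of $E_0$ and its Frobenius eigenvalues at the closed points of this model are Weil numbers of weight $b$. This property passes to subquotients, and there is no nonzero map between representations of different weights.

\begin{proposition}\label{prop:generic}
Let $T$ be a regular proper scheme over $E_0$. Then $V=H^b(T_{\bar E_0},\Q_p)$ has weight $b$, and its restriction to $G_{E_0\overline\F_p}$ is semisimple.
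\end{proposition}
\begin{proof}
By \cite[4.1 and 4.2]{dJ1}, each component of $T$ has an alteration that is smooth and projective over a finite extension of $E_0$. Lemma \ref{lem:trace} then shows that, after a finite extension of $E_0$, the representation $V$ embeds in the $b$-th cohomology of a smooth projective scheme. Both assertions can be checked on an open subgroup and pass to subrepresentations. So we may assume that $V\neq0$ and that $T$ is the generic fiber of a smooth projective morphism to a smooth, geometrically connected variety $U$ over a finite field.

Let $\cM$ be the convergent $F$-isocrystal on $U$ given by the $b$-th crystalline cohomology of this family \cite{Ogus}. We shrink $U$ so that its slopes are constant. Over an algebraically closed field, $\Q_p$-cohomology is the Frobenius-fixed part of rational crystalline cohomology \cite[II.5]{Ill}. Hence $S_1(\cM)$ has slope $0$, and it corresponds to $V$ under the equivalence between unit-root $F$-isocrystals and representations of $\pi_1(U)$ \cite{Crew}. By \cite{KM}, $\cM$ is pointwise pure of weight $b$, so $V$ has weight $b$. By \cite[Corollary 5.4]{Laz}, $\cM$ comes from an overconvergent $F$-isocrystal. Being pure, the latter is semisimple once its Frobenius structure is forgotten \cite[\S4.3]{AC}.

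Put $\bar U=U_{\overline\F_p}$ and let $V'$ be the socle of $V$ as a representation of $\pi_1(\bar U)$. It is stable under $\pi_1(U)$, so it corresponds to a subobject $\cN\subseteq S_1(\cM)$. By the semisimplicity just recalled, there is a retraction $u\colon\cM\to\overline\cN$ of isocrystals. Pull everything back to $\bar U$. Frobenius acts on morphisms of isocrystals by a semilinear bijection $\phi$, and $\phi(u)-u$ lies in the finite dimensional space $\Hom(\cM/\overline\cN,\overline\cN)$. By the Dieudonn\'e--Manin classification, $\phi-1$ is surjective on this space. We can therefore modify $u$ so that it commutes with Frobenius.

Now $u$ maps $S_1(\cM)$ to $S_1(\overline\cN)$, which equals $\cN$ by Theorem \ref{thm:DA}. So $V'$ has a $\pi_1(\bar U)$-stable complement in $V$. This complement has zero socle, whence $V=V'$.
\end{proof}

\begin{corollary}\label{cor:generic}
Let $f\colon X\to Y$ be a proper surjective morphism of varieties with $X$ smooth. Then $H^b(X_{\bar\eta_Y},\Q_p)$ is a semisimple representation of $G_{k(Y)}$.
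\end{corollary}
\begin{proof}
Descend $f$ to $X_0\to Y_0$ over a finitely generated subfield $k_0\subset k$, and set $E_0=k_0(Y_0)$. The generic fiber of $X_0\to Y_0$ is regular. The group $G_{k(Y)}$ acts through its image $G_{E_0\bar k_0}$ in $G_{E_0}$, which is normal in $G_{E_0\overline\F_p}$. Apply Proposition \ref{prop:generic} and Clifford's theorem.
\end{proof}

\section{A local invariant cycle theorem}\label{sec:codim1}

In this section we show that no composition factor of a direct image is supported on a divisor of a smooth base. We begin with a lemma on Frobenius modules.

\textbf{Notation}: Let $\kappa$ be an algebraically closed field of characteristic $p$. Put $\fS=W(\kappa)[[t]]$, with the Frobenius lift $\sigma(t)=t^p$. Let $\Gamma$ be the $p$-adic completion of $\fS[1/t]$. For $v=\sum_{i\in\Z}v_it^i\in\Gamma[1/p]$ and $0<\epsilon<1$, set $\|v\|_\epsilon=\sup_i|v_i|\epsilon^i$. Let $\Gamma_{\rm con}\subset\Gamma$ be the subring of those $v$ for which $\|v\|_\epsilon$ is finite for some $\epsilon$. Finally, let $\Gamma^{\rm perf}$ be the ring of Witt vectors of the perfect closure of $\kappa((t))$. It contains $\Gamma$, compatibly with Frobenius.

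A $(\sigma,\nabla)$-module over $\Gamma_{\rm con}$ or $\Gamma$ is a finite free module with a connection and a horizontal Frobenius whose linearization becomes bijective after inverting $p$. Kedlaya's theorem \cite[Theorem 5.1]{Ked} states that extension of scalars from $\Gamma_{\rm con}$ to $\Gamma$ is fully faithful on $(\sigma,\nabla)$-modules.

\begin{lemma}\label{lem:fixed}
Let $H$ be a finitely generated $\fS$-module with a $\sigma$-linear map $\varphi$ and a derivation $\theta$ over $t\frac{d}{dt}$ satisfying $\theta\varphi=p\varphi\theta$. Put $M=H[1/p]$ and suppose that $\varphi$ induces an isomorphism $\sigma^*M\cong M$. Then $M$ is free over $\fS[1/p]$, and
\[
M^{\varphi=1}=(M\otimes_\fS\Gamma^{\rm perf})^{\varphi=1}.
\]
\end{lemma}
\begin{proof}
The ring $\fS[1/p]$ is a principal ideal domain, and the torsion submodule of $M$ is finite dimensional over $W(\kappa)[1/p]$. The functor $\sigma^*$ multiplies this dimension by $p$, so the dimension is zero and $M$ is free. We may replace $H$ by its image in $M$. Then $H\otimes\Gamma_{\rm con}$ is a $(\sigma,\nabla)$-module.

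Let $v\in H\otimes\Gamma^{\rm perf}$ be fixed by $\varphi$. The module $H\otimes(\Gamma^{\rm perf}/\Gamma)$ is $p$-torsion-free and $p$-adically separated, and $\varphi$ is locally nilpotent on its reduction modulo $p$. So it has no nonzero fixed vector, and $v\in H\otimes\Gamma$. We have $\theta v=\theta\varphi^mv=p^m\varphi^m\theta v$ for all $m$, and hence $\theta v=0$. By Kedlaya's theorem, $v\in H\otimes\Gamma_{\rm con}$.

Write $v=\sum v_it^i$ as a column vector in a basis of $M$, and choose $\epsilon$ with $\|v\|_\epsilon<\infty$. The equation $\varphi v=v$ reads $\sigma(v)=\Psi v$ for a matrix $\Psi$ over $\fS[1/p]$. Let $c$ bound the absolute values of the coefficients of $\Psi$. Then $\|v\|_{\epsilon^p}=\|\sigma(v)\|_\epsilon\leq c\|v\|_\epsilon$, and $c$ does not depend on $\epsilon$. Iterating, we get for $i<0$
\[
|v_i|\leq c^m\,\epsilon^{|i|p^m}\,\|v\|_\epsilon\qquad\text{for all }m.
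\]
Thus $v_i=0$ for $i<0$, that is, $v\in M$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $A$ be a complete discrete valuation ring of characteristic $p$ with separably closed residue field and fraction field $E$. Let $\cX$ be a regular scheme, proper and flat over $A$. Then for every $b$ the map
\[
H^b(\cX,\Q_p)\to H^b(\cX_{\bar E},\Q_p)^{G_E}
\]
is bijective.
\end{theorem}
\begin{proof}
We may assume that $\cX$ is connected. By \cite[Theorem 6.5]{dJ1} it has an alteration $\cX'$ that is projective and strictly semistable over a finite extension $A'$ of $A$, say with fraction field $E'$. By Lemma \ref{lem:trace}, the map in question is a direct summand of the corresponding map for $\cX'$ over $A$. The latter is also the map for $\cX'$ over $A'$, because the cohomology of $\cX'\otimes_A\bar E$ is induced from the representation of $G_{E'}$ on the cohomology of $\cX'\otimes_{A'}\bar E$. So we may assume that $\cX$ is strictly semistable.

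Write $A=\kappa_0[[t]]$ and let $\kappa=\bar\kappa_0$. Base change to $\kappa[[t]]$ preserves strict semistability. By proper base change it preserves $H^b(\cX,\Q_p)$ and $H^b(\cX_{\bar E},\Q_p)$, and it can only enlarge the space of invariants. Hence we may assume that $A=\kappa[[t]]$.

Give $\cX$ and $\fS$ the logarithmic structures defined by $t=0$, and let $C$ be the log crystalline cohomology complex of $\cX$ over $\fS$. It is a perfect complex of $\fS$-modules, and $C\otimes_\fS W(\bar E)$ computes the crystalline cohomology of $\cX_{\bar E}$. The linearization of its Frobenius $\varphi$ is an isomorphism after inverting $p$. Its cohomology modules carry the logarithmic Gauss--Manin connection, for which $\varphi$ is horizontal. For these facts see \cite[\S6]{Kato} and \cite[\S\S2--3, in particular 2.24]{HK}. They say that $H=H^b(C)$ satisfies the hypotheses of Lemma \ref{lem:fixed}.

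The natural map from $R\Gamma(\cX,\Z_p)$ to the fiber of $\varphi-1$ on $C$ is an isomorphism. Indeed, this can be checked modulo $p$ and on sheaves in the \'etale topology of $\cX$. There $C$ is computed by the relative logarithmic de Rham complex, on which $\varphi$ vanishes in positive degrees and is the $p$-th power map in degree $0$. So the assertion is the Artin--Schreier sequence. The same argument applies to $\cX_{\bar E}$ over $W(\bar E)$, compatibly with base change and with $G_E$.

The map $\varphi-1$ is surjective on any finitely generated Frobenius module over the Witt vectors of an algebraically closed field. It is also bijective on $tH^i(C)$, where $\varphi$ is topologically nilpotent, and therefore surjective on $H^i(C)$. With $M=H[1/p]$ we conclude that
\[
H^b(\cX,\Q_p)=M^{\varphi=1},\qquad H^b(\cX_{\bar E},\Q_p)=(M\otimes_\fS W(\bar E))^{\varphi=1}.
\]
Since $M$ is free and $W(\bar E)^{G_E}=\Gamma^{\rm perf}$, the theorem follows from Lemma \ref{lem:fixed}.
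\end{proof}

\begin{proposition}\label{prop:divisor}
Let $B$ be a smooth variety and $\Delta\subset B$ a prime divisor. Let $K\in D(B,\Q_p)$ be either lisse, or equal to $Rg_*\Q_p$ for a proper surjective morphism $g$ from a smooth variety. Then no composition factor of any $\cP^c(K)$ has support $\Delta$.
\end{proposition}
\begin{proof}
Put $h=\dim B$. Let $\eta$ and $\xi$ be the generic points of $B$ and $\Delta$, and let $G_\xi\subseteq G_{k(B)}$ be the Galois group of the fraction field of the strict henselization at $\xi$. The specialization maps
\begin{equation}\label{eq:sp}
H^i(K)_{\bar\xi}\to\bigl(H^i(K)_{\bar\eta}\bigr)^{G_\xi}
\end{equation}
are bijective. This is clear if $K$ is lisse. Otherwise apply Theorem \ref{thm:local} over the completed strict henselization, where the total space is still regular by excellence.

Let $Q\in\Perv(B,\Q_p)$. Its stalk at $\bar\eta$ is a representation $V(Q)$ in degree $-h$, and its stalk at $\bar\xi$ lies in degrees $-h$ and $-h+1$. The condition on local cohomology at $\bar\xi$ shows that $H^{-h}(Q)_{\bar\xi}\to V(Q)^{G_\xi}$ is injective. Consider the additive function
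\[
\chi(Q)=\dim H^{-h}(Q)_{\bar\xi}-\dim H^{-h+1}(Q)_{\bar\xi}.
\]
We always have $\chi(Q)\leq\dim V(Q)^{G_\xi}$. The inequality is strict if $Q$ has support $\Delta$, since then $\chi(Q)<0$.

The perverse filtration of $K$ gives exact sequences
\[
0\to H^{-h+1}(\cP^{c-1}K)_{\bar\xi}\to H^{c-h}(K)_{\bar\xi}\to H^{-h}(\cP^cK)_{\bar\xi}\to0,
\]
and \eqref{eq:sp} factors through the last term. Therefore the first term vanishes for all $c$, and $P=\cP^cK$ satisfies $\chi(P)=\dim V(P)^{G_\xi}$. Let $Q$ run over the composition factors of $P$, with multiplicity. Either $G_\xi$ acts trivially on $V(P)$, or $V(P)$ is semisimple by Corollary \ref{cor:generic}. In both cases
\[
\sum_Q\chi(Q)=\chi(P)=\dim V(P)^{G_\xi}=\sum_Q\dim V(Q)^{G_\xi}.
\]
So none of the inequalities is strict, and no $Q$ has support $\Delta$.
\end{proof}

\section{The decomposition theorem}\label{sec:decomposition}

We now pass from divisors on a smooth base to arbitrary supports on an arbitrary base.

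\begin{proposition}\label{prop:support}
Let $f\colon X\to Y$ be a proper surjective morphism of varieties with $X$ smooth. Then every $\cP^c(Rf_*\Q_p)$ has pure support $Y$.
\end{proposition}
\begin{proof}
Suppose that $\cP^c(Rf_*\Q_p)$ has a composition factor $Q$ whose support $Z$ has dimension $s<\dim Y$.

\emph{Step 1: making $Z$ finite over a base.} By Lemma \ref{lem:simple}(1) we may assume that $Y$ is a closed subvariety of $\A^N$. Choose a morphism from $Y$ to $S=\A^s$ that is dominant on $Z$, and let $\bar Y$ be the closure of $Y$ in $\PP=\PP^N_S$. Compactify $X$ to a variety proper over $\bar Y$, and let $X'$ be a smooth alteration of it \cite[Theorem 4.1]{dJ1}. Over $Y$, Lemma \ref{lem:trace} shows that $Rf_*\Q_p$ is a direct summand of the direct image of $\Q_{p,X'}$. By Lemma \ref{lem:simple}(1) we may replace $X$ by $X'$, $Y$ by $\bar Y$, and $Z$ by its closure.

We now regard $f$ as a proper map to $\PP$ and put $K=Rf_*\Q_p$. The generic fiber of $Y\to S$ has positive dimension, and $Z\to S$ is proper, dominant and generically finite. After shrinking $S$, we may assume that $Z$ is smooth and finite over $S$, that $Q=L[s]$ for a nonzero lisse $\Q_p$-sheaf $L$ on $Z$, and that the direct image of $K$ on $S$ is lisse.

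\emph{Step 2: the Radon transform.} Let $B$ be the dual projective space over $S$, let $H\subset\PP\times_SB$ be the universal hyperplane, and let $U$ be its complement. The projection $u\colon U\to\PP$ is smooth of relative dimension $N$, and the projection $v\colon U\to B$ is affine. By (P2) and (P3), the functor
\[
\mathcal R=Rv_!\,u^*[N]\colon D(\PP,\Q_p)\to D(B,\Q_p)
\]
is $t$-exact. In particular $\mathcal R(Q)$ is a subquotient of $\cP^c(\mathcal RK)$.

We compute $\mathcal R(Q)$. The variety $B_Z=Z\times_SB$ is smooth of dimension $N+s$, and $\nu\colon B_Z\to B$ is finite. The intersection $H_Z=H\cap B_Z$ is a $\PP^{N-1}$-bundle over $Z$, so it is a smooth prime divisor of $B_Z$. Let $j$ be the inclusion of its complement and let $L'$ be the pullback of $L$ to $B_Z$. Then $\mathcal R(Q)=\nu_*j_!j^*L'[N+s]$, and there is an exact sequence of perverse sheaves
\[
0\to L'|_{H_Z}[N+s-1]\to j_!j^*L'[N+s]\to L'[N+s]\to0 .
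\]
Applying the exact functor $\nu_*$, we find a subobject of $\mathcal R(Q)$ whose support is the prime divisor $\Delta=\nu(H_Z)$ of $B$. Hence $\cP^c(\mathcal RK)$ has a composition factor with support $\Delta$.

\emph{Step 3: the contradiction.} Let $g\colon X\times_\PP H\to B$ be the projection. Its source is a $\PP^{N-1}$-bundle over $X$, and so is a smooth variety. The map $g$ is proper. It is surjective because every hyperplane meets the generic fiber of $Y\to S$. The decomposition of $\PP\times_SB$ into $U$ and $H$, together with proper base change, gives a triangle
\[
\mathcal RK[-N]\to K'\to Rg_*\Q_p ,
\]
where $K'$ is the pullback to $B$ of the direct image of $K$ on $S$. The complex $K'$ is lisse. By Proposition \ref{prop:divisor}, no perverse cohomology sheaf of $K'$ or of $Rg_*\Q_p$ has a composition factor with support $\Delta$. The same is then true of $\mathcal RK$, contrary to Step 2.
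\end{proof}

\begin{theorem}\label{thm:decomposition}
Let $f\colon X\to Y$ be a proper surjective morphism of varieties with $X$ smooth. Put $d=\dim Y$, $r=\dim X-d$ and $\bar\eta=\bar\eta_Y$. Then in $D(Y,\Q_p)$
\[
Rf_*\Q_p\cong\bigoplus_{b=0}^r\IC_Y\bigl(H^b(X_{\bar\eta},\Q_p)\bigr)[-d-b].
\]
\end{theorem}
\begin{proof}
Put $P^b=\cP^{d+b}(Rf_*\Q_p)$. By Proposition \ref{prop:support} it has pure support $Y$, and by Corollary \ref{cor:generic} its generic stalk $H^b(X_{\bar\eta},\Q_p)$ is semisimple. Lemma \ref{lem:simple} gives $P^b=\IC_Y(H^b(X_{\bar\eta},\Q_p))$. In particular $P^b=0$ unless $0\leq b\leq r$. To split the complex we cut the fibers by hyperplanes, as in \cite{Kol}.

\begin{claim}
For $0\leq b\leq r$ there is a proper morphism $X'\to X$, where $X'$ is a disjoint union of smooth varieties of dimension $d+b$ mapping onto $Y$, such that $H^b(X_{\bar\eta},\Q_p)\to H^b(X'_{\bar\eta},\Q_p)$ is injective.
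\end{claim}
\begin{proof}[Proof of Claim]
Choose an alteration $T$ of the generic fiber that is smooth and projective over a finite extension of $k(Y)$. By Bertini's theorem, we can cut $T$ by $r-b$ successive smooth hyperplane sections to get $T'\subseteq T$ of dimension $b$. At each step the complement of the section is smooth and affine of dimension $>b$, so its geometric $H^b_c$ vanishes by (P2) and (P3). Hence restriction from $T$ to $T'$ is injective on $H^b$. Extend each component of $T'$ to a variety proper over $X$, and let $X'$ be the disjoint union of smooth alterations of these varieties. Both alterations are injective on the cohomology of geometric generic fibers, by Lemma \ref{lem:trace}.
\end{proof}

Let $f'\colon X'\to Y$ be the composite and let $P'=\cP^{d+b}(Rf'_*\Q_p)$. By the first paragraph, applied to the components of $X'$, the object $P'$ is semisimple and $Rf'_*\Q_p$ lies in perverse degrees $\leq d+b$. The map $P^b\to P'$ is injective on generic stalks. Since $P^b$ has pure support $Y$, it is injective, and so it has a retraction. The composite
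\[
Rf_*\Q_p\to Rf'_*\Q_p\to P'[-d-b]\to P^b[-d-b]
\]
induces the identity on $\cP^{d+b}$. Together, these maps for $0\leq b\leq r$ give the required isomorphism.
\end{proof}

The theorem extends to singular varieties and to coefficients of geometric origin, in parallel with Saito's extension \cite{Sai} of Koll\'ar's theorems.

\begin{corollary}
Let $f\colon X\to Y$ be any proper surjective morphism of varieties. Let $Q$ be a direct summand of some $\cP^c(Rg_*\Q_p)$, where $g\colon X'\to X$ is proper and surjective and $X'$ is a smooth variety. For example, $Q$ may be $\IC_X(\Q_p)$. Then $Rf_*Q$ is a direct sum of shifts of simple perverse sheaves with support $Y$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:decomposition} for $g$, the complex $Rf_*Q[-c]$ is a direct summand of $R(fg)_*\Q_p$. A direct summand of a complex that splits as the sum of its perverse cohomology sheaves also splits in this way, so the assertion follows from Theorem \ref{thm:decomposition} for $fg$. To obtain $\IC_X(\Q_p)$, take $g$ to be a smooth alteration.
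\end{proof}

\section{Higher direct images of Witt canonical sheaves}\label{sec:witt}

Let $f\colon X\to Y$, $d$ and $r$ be as in Theorem \ref{thm:decomposition}. Let $W_m\omega_X$ be the top term of the de Rham--Witt complex of length $m$, and let $W\omega_X=\varprojlim W_m\omega_X$. With its Cartier operator $C$, the sheaf $\cF^i_m=R^if_*W_m\omega_X$ is a coherent $W_m$-Cartier module. The category of \emph{$W_m$-Cartier crystals} is the quotient of the category of such modules by those on which $C$ is nilpotent. Its objects have finite length.

We use the main theorem of \cite{Ba2}. It states that Grothendieck duality, followed by the Riemann--Hilbert correspondence, is an anti-equivalence from the bounded derived category of $W_m$-Cartier crystals to $D^b_c(-,\Z/p^m)$, which commutes with proper direct images and takes the standard $t$-structure to the perverse one. By construction it commutes with restriction to open sets and sends $W_m\omega_X[d+r]$ to $\Z/p^m$. So it sends $\cF^i_m$ to $\cP^{d+r-i}(Rf_*\Z/p^m)$.

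\begin{theorem}\label{thm:witt}
There is an integer $e$ with the following properties for all $i$ and $m$.
\begin{enumerate}
\item If $\mathcal G$ is a Cartier submodule or a Cartier quotient of $R^if_*W_m\omega_X$ whose support is not $Y$, then $C$ is nilpotent on $p^e\mathcal G$.
\item Every local section of $R^if_*W\omega_X$ that vanishes on a dense open subset is killed by $p^e$. If $i>r$, then $p^eR^if_*W\omega_X=0$.
\item In the derived category of $W_m$-Cartier crystals there are maps in both directions between $Rf_*W_m\omega_X$ and $\bigoplus_iR^if_*W_m\omega_X[-i]$ whose composites are $p^e$.
\end{enumerate}
\end{theorem}
\begin{proof}
Call a family of objects \emph{bounded} if a single power of $p$ kills all of them. Put $K=Rf_*\Lambda$, so that $K_m=Rf_*\Z/p^m$. Let $M^c=\cP^cK$ in $\Ind\mathcal A(Y)$, and let $N^c=(M^c)^\circ$.

(1) We must show that the subobjects and quotients of the $\cP^c(K_m)$ with support different from $Y$ form a bounded family. By Lemma \ref{lem:cofinite} and the exact sequence
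\[
0\to M^{c-1}/p^mM^{c-1}\to\cP^c(K_m)\to{}_{p^m}M^c\to0,
\]
it suffices to prove this for the objects ${}_{p^m}N$, where $N=N^c$. All their composition factors occur in ${}_pN$. So there is a single proper closed subset $\iota\colon Z\to Y$ on which all the subobjects and quotients in question are supported.

By Proposition \ref{prop:support}, a subobject or quotient of $N$ that is supported on $Z$ vanishes in $\Perv(Y,\Q_p)$, and hence is killed by a power of $p$. Applying this to the largest subobject of $N$ supported on $Z$ settles the case of subobjects. A quotient of ${}_{p^m}N$ supported on $Z$ is a quotient of $\cP^0\iota^*({}_{p^m}N)$. As $N$ is divisible, we have an exact sequence
\[
\cP^{-1}(\iota^*N)/p^m\to\cP^0\iota^*({}_{p^m}N)\to\cP^0(\iota^*N).
\]
The terms on the left form a bounded family by Lemma \ref{lem:cofinite}. The term on the right is a quotient of $N$ supported on $Z$. This proves (1).

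(2) For a Cartier module $\cF$, let $\cF^{\rm perf}$ be its inverse limit along $C$. On coherent modules this inverse system is Mittag-Leffler, so perfection is exact, and it kills nilpotent modules. Moreover $W\omega_X=R\varprojlim_m(W_m\omega_X)^{\rm perf}$. For these facts see \cite[\S2]{Ba1}. For fixed $m$, the images of $\cF^i_{m+s}\to\cF^i_m$ stabilize as crystals when $s$ grows. Hence the system $(\cF^i_m)^{\rm perf}$ is also Mittag-Leffler on affine open sets, and
\[
R^if_*W\omega_X=\varprojlim_m(\cF^i_m)^{\rm perf}.
\]
Let $\mathcal G_m\subseteq\cF^i_m$ be the Cartier submodule of sections that vanish on a dense open subset. If a section $w$ of $R^if_*W\omega_X$ vanishes on a dense open subset, then all its components lie in the modules $\mathcal G_m$. The image of $p^ew$ in $(\cF^i_m)^{\rm perf}$ therefore lies in $(p^e\mathcal G_m)^{\rm perf}$, which is zero by (1). If $i>r$, then $\mathcal G_m=\cF^i_m$, and this argument applies to every section.

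(3) By Theorem \ref{thm:decomposition}, there are maps in both directions between $K$ and $\bigoplus_cN^c[-c]$ in $D_{\rm tor}(Y)$ whose composites are $p^a$ for some $a$. Applying $R\mathcal{H}om(\Z/p^m,-)$ gives such maps between $K_m$ and $\bigoplus_c({}_{p^m}N^c)[-c]$ in $D^b_c(Y,\Z/p^m)$. Compose them with the maps that they induce on perverse cohomology. This yields maps between $K_m$ and $\bigoplus_c\cP^c(K_m)[-c]$ whose composites are $p^{2a}$. Now apply the anti-equivalence.
\end{proof}

\begin{remark}
The assertion about quotients in (1) has content even when $f$ is birational and $i=0$. It says that any Cartier submodule of $f_*W_m\omega_X$ with the same generic stalk agrees with $f_*W_m\omega_X$, up to nilpotence and a power of $p$ independent of $m$. In this sense resolutions of singularities compute Witt vector test modules in every characteristic.
\end{remark}

\section{Composition factors of local cohomology modules}\label{sec:length}

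Let $I$ be any ideal of $R=k[x_1,\dots,x_n]$ and let $X=V(I)$. By \cite{dJ1} and \cite[\S6.2]{Del}, there is a proper hypercovering $f_\bullet\colon X_\bullet\to X$ in which every $X_a$ is smooth. For a closed subvariety $Z\subseteq X$, let $X_a^Z$ be the union of the connected components of $X_a$ with image $Z$, and put
\[
C^{a,b}_Z=H^b\bigl((X^Z_a)_{\bar\eta_Z},\Q_p\bigr).
\]
Define $C^{a,b}_Z\to C^{a+1,b}_Z$ as the alternating sum of the pullbacks along the face maps, where a face map contributes zero on a component of $X^Z_{a+1}$ that it sends outside $X^Z_a$. The proof below shows that $C^{\bullet,b}_Z$ is a complex. Its terms are semisimple representations of $G_{k(Z)}$ by Corollary \ref{cor:generic}.

\begin{theorem}\label{thm:factors}
For every $q$, the perverse sheaf $\cP^q(\Q_{p,X})$ has a finite filtration whose graded pieces are the semisimple objects
\[
\bigoplus_Z\IC_Z\bigl(H^a(C_Z^{\bullet,\,q-a-\dim Z})\bigr),\qquad 0\leq a\leq q.
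\]
\end{theorem}
\begin{proof}
By cohomological descent \cite[V\textsuperscript{bis}]{SGA4}, $\Lambda_X$ is the totalization of the complexes $Rf_{a*}\Lambda$. A complex in ordinary degrees $\geq0$ lies in perverse degrees $\geq0$. So we obtain a convergent first quadrant spectral sequence in $\Perv(X,\Q_p)$
\[
E_1^{a,c}=\cP^c(Rf_{a*}\Q_p)\Longrightarrow\cP^{a+c}(\Q_{p,X}).
\]
Theorem \ref{thm:decomposition}, applied to each component of $X_a$ and its image, gives
\[
E_1^{a,c}=\bigoplus_Z\IC_Z\bigl(C_Z^{a,\,c-\dim Z}\bigr).
\]
There are no nonzero maps between simple objects with different supports. Hence the pages of the spectral sequence, with their differentials, split as direct sums indexed by $Z$. On generic stalks, the $Z$-part of $d_1$ is the map defined above. It remains to show that $d_s=0$ for $s\geq2$.

Any given differential involves only finitely many $X_a$. Choose a finitely generated field $k_0\subset k$ over which $X$, these schemes, their components, their images and the maps between them are all defined. Let $E_0$ be the function field of the resulting model of $Z$. The group $\Aut(k/k_0)$ acts on these schemes and preserves the perverse $t$-structure. Therefore the generic stalk of the $Z$-part of $d_s$ commutes with every automorphism of $\overline{k(Z)}$ that preserves $k$ and fixes $E_0$. Since $k$ and $\bar E_0$ are linearly disjoint over $\bar k_0$, every element of $G_{E_0}$ extends to such an automorphism.

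Thus we have a $G_{E_0}$-equivariant map from a subquotient of $C^{a,b}_Z$ to a subquotient of $C_Z^{a+s,\,b-s+1}$. By Proposition \ref{prop:generic} these have weights $b$ and $b-s+1$. For $s\geq2$ the map is therefore zero, and $d_s=0$ by Lemma \ref{lem:simple}.
\end{proof}

For a $\Q_p$-representation $V$ with a stable lattice $V_0$, let $\bar l(V)$ be the length of the representation $V_0/pV_0$. It does not depend on $V_0$, and it is at least the length of $V$.

\begin{corollary}\label{cor:length}
For every closed subvariety $Z\subseteq X$, the number of $F_R$-module composition factors of $H^j_I(R)$ with support $Z$ is at least
\[
\sum_{a+b=n-j-\dim Z}\bar l\bigl(H^a(C^{\bullet,b}_Z)\bigr).
\]
The sum of these numbers over all $Z$ is a lower bound for both $l_{F_R}(H^j_I(R))$ and $l_{D(R,k)}(H^j_I(R))$.
\end{corollary}
\begin{proof}
Put $q=n-j$ and $M^q=\cP^q(\Lambda_X)$. The sequence $0\to\F_p\to\Lambda\to\Lambda\to0$ and Theorem \ref{thm:factors} give the following identity in $K_0(\mathcal A(X))$:
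\begin{equation}\label{eq:K0}
[\cP^q(\F_{p,X})]=\sum_{a+b+\dim Z=q}\rho\bigl(\IC_Z(H^a(C_Z^{\bullet,b}))\bigr)+[M^q/pM^q]+[M^{q-1}/pM^{q-1}].
\end{equation}
All terms on the right are effective. Represent $\IC_Z(V)$ by a divisible object $N$. Then $N$ vanishes outside $Z$, and its generic stalk on $Z$ is $V/V_0$ for a stable lattice $V_0$. So ${}_pN$ has generic stalk $V_0/pV_0$. By (P1), the class $\rho(\IC_Z(V))=[{}_pN]$ contains exactly $\bar l(V)$ simple objects with support $Z$. The first assertion now follows from (P4). The second follows because every $F_R$-submodule is a $D(R,k)$-submodule \cite[\S5]{Lyu}.
\end{proof}

\begin{remark}
Suppose that $H^j_I(R)$ is nonzero for only one value of $j$, as happens for a hypersurface. Then $M^q$ is divisible for every $q$, and the last two terms of \eqref{eq:K0} vanish. In this case the composition factors of $H^j_I(R)$ are exactly those of the reductions modulo $p$ of the objects listed in Theorem \ref{thm:factors}. These reductions may contain factors with smaller support, which Corollary \ref{cor:length} does not count.
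\end{remark}

\begin{example}\label{ex:cone}
Let $X\subseteq\A^n$ be the cone over a smooth projective variety $T$ of dimension $d-1\geq1$, and let $f$ be the blowup of the vertex. By Theorem \ref{thm:decomposition}, $Rf_*\Q_p[d]=\IC_X(\Q_p)$. The cone of $\Q_{p,X}\to Rf_*\Q_p$ is the reduced cohomology of $T$, placed at the vertex. So $\cP^d(\Q_{p,X})$ has length $1+\dim H^{d-1}(T,\Q_p)$, and this is the bound of Corollary \ref{cor:length}. On the other hand, the formula of \cite{KMSZ} for isolated singularities gives
\[
l_{F_R}(H^{n-d}_I(R))=l_{D(R,k)}(H^{n-d}_I(R))=1+\dim H^{d-1}(T,\F_p).
\]
Since $H^d(T,\Z_p)=0$, the bound is attained exactly when $H^{d-1}(T,\Z_p)$ is torsion-free.
\end{example}

Our methods see only the slope $0$ part of $p$-adic cohomology, which is why nilpotence appears in Theorem \ref{thm:witt}(1). In view of \cite[Theorem A]{Ba1} and \cite[Theorem B]{BBP}, one may hope for a version that covers all slopes less than $1$.

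\begin{question}
Let $f\colon X\to Y$ be proper and surjective with $X$ smooth. Is there a single power of $p$ that kills the torsion subsheaf of $R^if_*W_m\omega_X$ for all $i$ and $m$?
\end{question}

\end{document}
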